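\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand\R{{\mathbb R}}
\newcommand\Z{{\mathbb Z}}
\newcommand\T{{\mathbb T}}
\newcommand\Dc{{\mathbf D}}
\newcommand\G{{\mathcal G}}
\newcommand\Lc{{\mathcal L}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\im}{Im}

\newtheorem{thm}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\begin{document}

\title[Semiperiodic Schr\"odinger Maps]{On Semiperiodic Schr\"odinger Maps down to the Scaling Regularity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study Schr\"odinger maps from $\R^n\times\T^d$ into the sphere. For $n\ge2$ and $n+d\ge4$ we prove large-data local well-posedness in $H^s$ for all $s>\frac{n+d}{2}$, which is the whole range above scaling. For $n\ge3$ we prove that small solutions are global and scatter, and when also $n+d\ge5$ we do so in the critical space $B^{(n+d)/2}_{2,1}$. The main tool is a Strichartz estimate for magnetic Schr\"odinger equations in the presence of closed geodesics.
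\end{abstract}

\maketitle

\section{Introduction}

The low-regularity theory of the Schr\"odinger map (or Landau--Lifshitz) equation
\begin{equation}\label{eq:SM}
\partial_tu=u\times\Delta u,\qquad u(0)=u_0,\qquad u(t):X\to\mathbb S^2\subset\R^3,
\end{equation}
has been developed mostly for $X=\R^D$, where the scaling exponent is $s=D/2$. Energy methods give local solutions in Sobolev spaces above the exponent $D/2+1$ (\cite{SSB}, \cite{DW}, \cite{M}). For small data, Ionescu and Kenig \cite{IK1} lowered this to $s>(D+1)/2$ and Bejenaru \cite{B1} to $s>D/2$. Global results followed in the critical Besov space (\cite{IK2}, \cite{B2}) and in the critical Sobolev space (\cite{BIK}, \cite{BIKT}). These arguments recover the derivative in the nonlinearity from the fact that fast waves leave compact sets quickly. The resulting local smoothing effect fails in the presence of a closed geodesic \cite{Doi}, and it has been an open problem whether the scaling exponent can be reached on a domain that contains one. The strongest result we know of is the recent theorem of Tu and Zhou \cite{TZ}, which gives local well-posedness on $\T^D$, $D\ge3$, for $s>D/2+1/2$.

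Here we consider the waveguides
$$X=\R^n\times\T^d,\qquad n\ge2,\quad d\ge1,\quad D=n+d,$$
where $\T^d$ is a rectangular torus with arbitrary periods. Every point of $X$ lies on a closed geodesic. For power nonlinearities a scale-invariant theory is available on such manifolds (see for example \cite{HTT}, \cite{HP}, \cite{Ba}). We show that \eqref{eq:SM} can be solved down to the scaling exponent as well.

Fix $Q=(0,0,1)$. For a function space $Z$ let $Z_Q$ be the set of maps $u:X\to\mathbb S^2$ with $u-Q\in Z$. Put
$$s_*=D/2\ \text{ if }D\ge4,\qquad s_*=7/4\ \text{ if }D=3.$$

\begin{thm}\label{thm:local}
Let $s>s_*$ and $R>0$. There is $T>0$ such that for every $u_0\in H^s_Q$ with $\|u_0-Q\|_{H^s}\le R$, equation \eqref{eq:SM} has a unique solution
$$u\in C([-T,T];H^s_Q)\quad\text{with}\quad\nabla u\in L^2([-T,T];L^\infty).$$
The map $u_0\mapsto u-Q$ is bounded and continuous from this set of data to $C([-T,T];H^s)$.
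\end{thm}

\begin{thm}\label{thm:global}
Let $n\ge3$. Let $Z=H^s$ with $s>D/2$, or let $D\ge5$ and $Z=B^{D/2}_{2,1}$. There is $\varepsilon>0$ such that for every $u_0\in Z_Q$ with $\|u_0-Q\|_Z\le\varepsilon$, equation \eqref{eq:SM} has a unique solution $u\in C(\R;Z_Q)$ with $\nabla u\in L^2(\R;L^\infty)$. It satisfies $\|u-Q\|_{L^\infty Z}\lesssim\|u_0-Q\|_Z$ and depends continuously on $u_0$ in this norm. Moreover $\mathfrak z=(u^1+iu^2)/(1+u^3)$ scatters: there are $\mathfrak z_\pm\in Z$ with
$$\lim_{t\to\pm\infty}\|\mathfrak z(t)-e^{it\Delta}\mathfrak z_\pm\|_Z=0.$$
\end{thm}

\noindent Thus for $D\ge4$ the trapping costs no derivatives. On $\R^2\times\T$ our range stops $1/4$ of a derivative short of scaling. This and the other cases left open are listed in Section 6.

Both theorems rest on a bound for $\nabla u$ in $L^2_tL^\infty_z$. In the Coulomb gauge, $\nabla u$ solves a Schr\"odinger equation with a magnetic term $A\cdot\nabla$. Consider a wave of frequency $N$ whose frequency in the Euclidean variables is $L$. It escapes more slowly than a typical wave by the factor $\Lambda\sim N/L$, and for large $\Lambda$ the magnetic term cannot be treated as a perturbation. On the other hand, such waves fill a thin region of frequency space, and for free solutions this improves the $L^2L^\infty$ bound by a power of $\Lambda$. We prove that the magnetic term costs only one factor of $\Lambda$, which the improvement absorbs. The new step is to cut space-time into slices along the level sets of a Morawetz weight, so that the magnetic term is perturbative on each slice.

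Several ingredients are borrowed. The frame formulation comes from \cite{CSU} and \cite{BIK}, and the relevance of a null structure was noticed in \cite{B1}. Weights built from the mass density of a second wave underlie the bilinear estimates of Planchon and Vega \cite{PV}, which were applied to Schr\"odinger maps by Smith \cite{Sm} and Dodson \cite{Dod}; a related method is used in \cite{TZ}. The subdivision of the time axis follows \cite{BGT} and \cite{KTz}. Global free estimates obtained by pairing Euclidean decay with a periodic estimate appear in \cite{HP} and \cite{Ba}.

\subsection{Plan of the paper} Section 2 contains the energy estimates and the gauge. In Section 3 we prove the linear estimate, assuming that a suitable weight exists. Section 4 constructs the weight from the solution, and Section 5 deduces the two theorems.

\subsection{Notation and Conventions} Points of $X$ are $z=(x,y)$, with dual variables $(\xi,\eta)$, and $|z|$ is the distance to the origin. Implicit constants may depend on $X$ and on the exponents involved. For dyadic $N\ge1$, $P_{\le N}$ is a smooth cutoff equal to $1$ for $|(\xi,\eta)|\le N$ and to $0$ for $|(\xi,\eta)|\ge2N$. We set $P_1=P_{\le1}$, $P_N=P_{\le N}-P_{\le N/2}$ and $P_{>N}=1-P_{\le N}$. The norm of $B^s_{q,\rho}$ is the $\ell^\rho$ norm of $N^s\|P_Nf\|_q$, and $L^{p,\rho}$ is the Lorentz space. We use the usual Bernstein, product and composition estimates, which hold on $X$ with their Euclidean proofs.

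Solutions are understood in the form $\partial_tu=\partial_j(u\times\partial_ju)$. A solution is \emph{smooth} if it is continuous in time with values in $H^k_Q$ for every $k$. The letter $J$ denotes a compact time interval containing $0$, and \emph{when $n=2$ we always assume $|J|\le1$}. Space-time norms are taken over $J$ unless we say otherwise.

\section{Preliminaries}

\subsection{Energy Estimates} We start with an elementary stability bound. See \cite{IK1} and \cite{SW} for related uniqueness arguments.

\begin{lemma}\label{lem:diff}
If $u,\tilde u\in C(J;H^1_Q)$ are solutions with gradients in $L^2L^\infty$, then
$$\|u-\tilde u\|_{L^\infty L^2}\le\|u(0)-\tilde u(0)\|_2\exp\big(C\|\nabla u\|_{L^2L^\infty}\|\nabla\tilde u\|_{L^2L^\infty}\big).$$
\end{lemma}

\begin{proof}
Since $u-\tilde u\in CH^1\cap C^1H^{-1}$, the equation gives
$$\frac12\frac{d}{dt}\|u-\tilde u\|_2^2=\int\det(u-\tilde u,\partial_ju,\partial_j\tilde u).$$
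The integrand is $O(|u-\tilde u|^2|\nabla u||\nabla\tilde u|)$. This is clear where $|u-\tilde u|\ge1$. Elsewhere $|u+\tilde u|\ge1$, and the inner products of the three columns with $u+\tilde u$ are $0$, $\partial_ju\cdot(\tilde u-u)$ and $\partial_j\tilde u\cdot(u-\tilde u)$. Now apply Gronwall's inequality.
\end{proof}

Let $u$ be a smooth solution and $\mathbf e$ a locally defined unit tangent field along $u$. Identify $a\mathbf e+a'u\times\mathbf e$ with $a+ia'\in\mathbb C$. Let $\psi_\alpha$ represent $\partial_\alpha u$, and set $A_\alpha=\partial_\alpha\mathbf e\cdot(u\times\mathbf e)$ and $\Dc_\alpha=\partial_\alpha+iA_\alpha$. Here $\partial_0=\partial_t$, Latin indices are spatial, and $\psi$, $A$, $\Dc$ denote the spatial parts. As in \cite{BIK},
\begin{equation}\label{eq:structure}
\Dc_\alpha\psi_\beta=\Dc_\beta\psi_\alpha,\qquad F_{\alpha\beta}:=\partial_\alpha A_\beta-\partial_\beta A_\alpha=\im(\psi_\alpha\bar\psi_\beta),\qquad\psi_0=i\Dc_j\psi_j.
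\end{equation}
With $T_{jk}=\operatorname{Re}(\psi_j\bar\psi_k)-\frac12\delta_{jk}|\psi|^2$ these identities imply
\begin{equation}\label{eq:cov}
(i\Dc_0+\Dc_j\Dc_j)\psi_k=-iF_{kj}\psi_j,\qquad F_{0k}=\partial_jT_{jk}.
\end{equation}
The quantities $F$, $T$ and $|\Dc^k\psi|$ do not depend on $\mathbf e$.

\begin{lemma}\label{lem:smooth}
Smooth data have a smooth local solution, which continues as long as $\int\|\nabla u\|_\infty^2\,dt$ is finite. For integers $k\ge1$ and $t\in J$,
\begin{equation}\label{eq:tame}
\|u(t)-Q\|_{H^{k+1}}\lesssim(1+\|\nabla u(t)\|_D)^k\exp\big(C_k\|\nabla u\|_{L^2L^\infty}^2\big)\|u_0-Q\|_{H^{k+1}}.
\end{equation}
\end{lemma}

\begin{proof}
We use Hamilton's interpolation inequality \cite[Section 12]{Ham}, whose proof by integration by parts applies to any metric connection. For $0\le j\le k$ and $2\le\rho\le\infty$ it states that
\begin{equation}\label{eq:Ham}
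\|\Dc^jf\|_{\rho_j}\lesssim\|f\|_\rho^{1-j/k}\|\Dc^kf\|_2^{j/k},\qquad\frac1{\rho_j}=\frac{1-j/k}{\rho}+\frac{j}{2k}.
\end{equation}
Commuting $\Dc^k$ through the first equation in \eqref{eq:cov} produces terms bounded by $|\Dc^{k_1}\psi||\Dc^{k_2}\psi||\Dc^{k_3}\psi|$ with $k_1+k_2+k_3=k$. By \eqref{eq:Ham} with $\rho=\infty$,
\begin{equation}\label{eq:covenergy}
\Big|\frac{d}{dt}\|\Dc^k\psi\|_2^2\Big|\lesssim\|\psi\|_\infty^2\|\Dc^k\psi\|_2^2,\qquad k\ge0.
\end{equation}

Next we compare norms. The function $|\Dc^k\psi|$ is bounded by a sum of products $\prod|\nabla^{j_i}u|$ with $j_i\ge1$ and $\sum j_i=k+1$. As $u$ is bounded, this gives $\|\Dc^k\psi\|_2\lesssim\|\nabla^{k+1}u\|_2$. Conversely, $|\nabla^{k+1}u|$ is bounded by a sum of products $\prod|\Dc^{j_i}\psi|$ with $\sum(j_i+1)=k+1$. Put $\alpha=\|\psi\|_{2k+2}$ and $\beta=\|\Dc^k\psi\|_2+\|\psi\|_2$. H\"older's inequality and \eqref{eq:Ham} with $\rho=2k+2$ give $\|\nabla^{k+1}u\|_2\lesssim\alpha^{k+1}+\beta$. Apply the Gagliardo--Nirenberg inequality $\|f\|_{2k+2}^2\lesssim\|f\|_D\|f\|_{W^{1,k+1}}$ to $f=|\psi|$, and use $|\nabla|\psi||\le|\Dc\psi|$ and \eqref{eq:Ham}. We get $\alpha^2\lesssim\|\psi\|_D\,\alpha^{1-1/k}\beta^{1/k}$, that is, $\alpha^{k+1}\lesssim\|\psi\|_D^k\beta$. Together with \eqref{eq:covenergy} and Lemma \ref{lem:diff} for $\tilde u=Q$, this proves \eqref{eq:tame}.

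On a closed manifold, smooth data have smooth local solutions by \cite{DW}. Approximate $u_0$ in every $H^k$ by maps equal to $Q$ for large $|x|$, and make these periodic in $x$ with a large period. The estimates above are uniform in the period. So is the bound $\|\psi\|_\infty\lesssim\sum_{k\le D}\|\Dc^k\psi\|_2$, which follows by applying Sobolev's inequality repeatedly to $|\Dc^k\psi|$. Hence the periodic solutions are bounded in every $H^k$ on a common interval, whose length is determined by a bound for $\sum_{k\le D}\|\Dc^k\psi(0)\|_2$. A subsequence converges to a smooth solution on $X$. The continuation criterion now follows from \eqref{eq:covenergy}.
\end{proof}

\subsection{The Coulomb Gauge} The kernel $\G$ of $\nabla\Delta^{-1}$ on $X$ is the periodization of the Euclidean kernel. Since $n\ge2$,
\begin{equation}\label{eq:G}
|\G(z)|\lesssim|z|^{1-D}\mathbf 1_{|z|\le1}+\langle x\rangle^{1-n}.
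\end{equation}
Given a smooth solution on $J$, define
\begin{equation}\label{eq:Coulomb}
A_k=\Delta^{-1}\partial_jF_{jk},\qquad A_0=-\Delta^{-1}\partial_j\partial_kT_{jk}.
\end{equation}
Then $\dv A=0$. The identities $dF=0$ and $F_{0k}=\partial_jT_{jk}$ show that the one-form $(A_0,A)$ has exterior derivative $F$. Subtracting $i(A_0,A)$ from the connection on $u^*T\mathbb S^2$ therefore gives a flat connection over $J\times X$. Its holonomy around each circle of $\T^d$ is independent of the base point. The holonomy is trivial, because $u\to Q$ in $C^1$ and $A\to0$ as $|x|\to\infty$. A parallel unit section is then a global frame $\mathbf e$ with coefficients \eqref{eq:Coulomb}, unique up to a constant rotation.

We work in this frame from now on. All derivatives of $\mathbf e$ are bounded, so $\psi\in C^1(J;H^k)$ for every $k$. Equation \eqref{eq:cov} becomes
\begin{equation}\label{eq:MSM}
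\Lc\psi_k=(A_0+|A|^2)\psi_k-iF_{kj}\psi_j,\qquad\Lc:=i\partial_t+\Delta+2iA\cdot\nabla.
\end{equation}

Fix $\sigma\ge D/2-1$ and $10<q<\infty$. Let $p=2$ if $n=2$ and $p=\frac{2n}{n-2}$ if $n\ge3$. Define
$$\|f\|_Y=\|f\|_{B^{D/q}_{q,1}}+\|f\|_{L^{p,2}},\qquad b(t)=\|\psi(t)\|_Y,\qquad K=\sup_{t\in J}\|\psi(t)\|_{B^\sigma_{2,1}},$$
and let $G_N=\Lc P_N\psi$. Recall that $B^\sigma_{2,1}\subset L^2\cap L^{D,1}$ and that $B^{D/q}_{q,1}$ is an algebra contained in $L^\infty$. The operators $\partial_j\partial_k\Delta^{-1}$ map $B^{D/q}_{q,1}$ to $L^\infty$, as one sees by applying Bernstein's inequality to each homogeneous dyadic piece.

\begin{lemma}\label{lem:pot}
At each time in $J$,
\begin{gather}
\|A\|_3+\|A\|_{L^{D,1}}+\|P_{>1}A\|_{B^\sigma_{2,1}}\lesssim K^2,\label{eq:A1}\\
\|A\|_\infty\lesssim\min(Kb,b^2),\qquad\|\nabla A\|_\infty+\|A_0\|_\infty\lesssim b^2,\label{eq:A2}\\
\sum_NN^\sigma\|G_N\|_2\lesssim(1+K^2)Kb^2.\label{eq:GN}
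\end{gather}
\end{lemma}

\begin{proof}
We have $|A|\lesssim|\G|*|\psi|^2$. The first term in \eqref{eq:G} lies in $L^1\cap L^{D',\infty}$ and the second in $L^3\cap L^{D,1}\cap L^{n',\infty}$. Young's inequality in Lorentz spaces gives
\begin{equation}\label{eq:A0}
\|A\|_3+\|A\|_{L^{D,1}}\lesssim\|\nabla u\|^2_{L^2\cap L^{D,1}}.
\end{equation}
Bernstein's inequality from $L^{2D/(D+2)}$ to $L^2$ gives $\|P_NA\|_2\lesssim\|\psi\|_D\|P_{>N/16}\psi\|_2$ for $N\ge16$, and $\|P_NA\|_2\lesssim\|\psi\|_D\|\psi\|_2$ for $2\le N<16$. This proves \eqref{eq:A1}.

The first term in \eqref{eq:G} contributes to $\|A\|_\infty$ at most a multiple of $\|\psi\|_\infty\|\psi\|_{L^{D,1}}$, and also of $\|\psi\|_\infty^2$. The second contributes at most a multiple of $\|\psi\|_p\|\psi\|_2$, and also of $\|\psi\|_{L^{2n,2}}^2$. As $p\le2n$, the first bound in \eqref{eq:A2} follows. The other follows from the algebra property.

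For \eqref{eq:GN}, the product estimate gives $\|\nabla A\|_{B^\sigma_{2,1}}+\|A_0\|_{B^\sigma_{2,1}}\lesssim Kb$. Splitting $A=P_1A+P_{>1}A$, we also have
$$\|Af\|_{B^\sigma_{2,1}}\lesssim\|A\|_\infty\|f\|_{B^\sigma_{2,1}}+K^2\|f\|_\infty.$$
Using this twice for the term $|A|^2\psi$, we find that the right side of \eqref{eq:MSM} has $B^\sigma_{2,1}$ norm $O((1+K^2)Kb^2)$.

It remains to bound $[A\cdot\nabla,P_N]\psi$. If $k_N$ is the kernel of $P_N$, the commutator has kernel $(A(z)-A(z'))\cdot\nabla k_N(z-z')$, so its norm on $L^2$ is $O(\|\nabla A\|_\infty)$. This suffices for $N<16$. For larger $N$ apply the same bound to $P_{\le N/16}A$, whose commutator involves only frequencies of $\psi$ comparable to $N$. With $A'=P_{>N/16}A$, the remaining terms satisfy
$$\|A'\cdot\nabla P_N\psi\|_2+\|P_N\dv(A'\psi)\|_2\lesssim\|\nabla A\|_\infty\|P_N\psi\|_2+\|\psi\|_\infty\|\nabla A'\|_2.$$
Multiply by $N^\sigma$ and sum, using $\sigma>0$.
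\end{proof}

\begin{lemma}\label{lem:data}
At a fixed time the following hold.
\begin{enumerate}
\item[(i)] If $s>\sigma+1$ and $\|u-Q\|_{H^s}\le R$, then $\|\psi\|_{B^\sigma_{2,1}}\le C(R)$.
\item[(ii)] If $\|u-Q\|_{B^{\sigma+1}_{2,1}}$ is small, then $\|\psi\|_{B^\sigma_{2,1}}\lesssim\|u-Q\|_{B^{\sigma+1}_{2,1}}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Wherever $u$ stays in a hemisphere we can use a frame that is a smooth function of $u$. Its fields $\psi'$ and $A'$ are smooth functions of $u$ times $\nabla u$. We then have $\psi=e^{i\vartheta}\psi'$, where $\nabla\vartheta=A'-A$ and hence $\Delta\vartheta=\dv A'$.

In case (i), $u$ is H\"older continuous, so this applies on every ball $\mathcal B$ of some radius depending on $R$. By \eqref{eq:A0} and interior elliptic regularity, $\vartheta$ minus a constant has norm at most $C(R)$ in $H^s(\frac12\mathcal B)$. Thus $\|\psi\|_{H^{s-1}(\frac12\mathcal B)}\le C(R)\|\nabla u\|_{H^{s-1}(\mathcal B)}$. Square and sum over a cover of bounded overlap.

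In case (ii) the auxiliary frame is global. The phase $\vartheta$ is single-valued, since $A'-A\to0$ as $|x|\to\infty$. The function $P_{>1}\vartheta=\Delta^{-1}\dv P_{>1}A'$ is bounded in $B^{\sigma+1}_{2,1}$, and all derivatives of $P_1\vartheta$ of positive order are bounded by \eqref{eq:A0}. Since $\sigma+1\ge D/2$, multiplication by $e^{i\vartheta}$ is bounded on $B^\sigma_{2,1}$.
\end{proof}

\section{The Magnetic Strichartz Estimate}

In this section $A$ is any real, divergence-free, bounded and smooth vector field on $J\times X$, and $\Lc=i\partial_t+\Delta+2iA\cdot\nabla$. Let $N\ge1$ and $N^{1/2}\le L\le4N$. Set
$$\Lambda=\frac{4N}{L},\qquad\theta=1-\frac2q,\qquad d'=\min(d,2),\qquad\lambda=\begin{cases}N^{1/q},&n=2,\\1,&n\ge3,\end{cases}$$
and
\begin{equation}\label{eq:S}
S=S(N,L)=\lambda^4N^{D\theta-2}\Lambda^{2-(n+d')\theta}\log(2\Lambda).
\end{equation}
We will see that free waves with $|\xi|\lesssim L$ and $|\eta|\lesssim N$ obey an $L^2L^q$ estimate with constant $O(S^{1/2})$. The next proposition shows that a magnetic potential dominated by a suitable weight costs a factor of $\Lambda$.

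\begin{prop}\label{prop:slice}
There are constants $0<\delta_1\le\delta_0\le\frac12$, depending only on $X$, with the following property. Let $\Gamma\ge1$ and $r(t)\ge0$, with $\int_Jr\le\Gamma$. Let $\Phi(t,x_1)$ be $C^1$ in $t$ and smooth in $x_1$, with $0\le\Phi\le\Gamma$. Suppose that $m=\partial_1\Phi$ satisfies
\begin{gather}
0\le\Lambda m\le\delta_1L,\qquad m(t,a)\le(1+\delta_1L|a-a'|)^2m(t,a'),\tag{W1}\\
|\partial_t\Phi|\le\delta_1Lm+r,\tag{W2}\\
|A(t,z)|\le m(t,x_1)+\Lambda L^{-1}r(t).\tag{W3}
\end{gather}
Let $v\in C^1(J;L^2)$ have spatial Fourier support in $\{|\xi-\xi^0|\le\delta_0L,\ |\eta|\le2N\}$, where $\xi^0_1=L$ and $|\xi^0|\le\sqrt nL$. If $\|v\|_{L^\infty L^2}\le E$ and $\|\Lc v\|_{L^1L^2}\le\Lambda E$, then
$$\|v\|_{L^2L^q}\lesssim\Gamma^{1/2}\Lambda S^{1/2}E.$$
\end{prop}

\subsection{Auxiliary Lemmas} Fix real bump functions $\varphi_0$ on $\R^n$ and $\varphi$ on $\R$, bounded by $1$, with $\varphi=1$ on $[-2,2]$. For $\xi^0\in\R^n$ let $\Pi$ be the multiplier with symbol $\varphi_0((\xi-\xi^0)/L)\prod_j\varphi(\eta_j/N)$. Its kernel has $L^1$ norm $O(1)$.

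\begin{lemma}\label{lem:kernel}
We have $\int_{|t|\le|J|}\|e^{it\Delta}\Pi\|_{L^{q'}\to L^q}\,dt\lesssim S$. Consequently $\|e^{it\Delta}\Pi f\|_{L^2L^q}\lesssim S^{1/2}\|f\|_2$.
\end{lemma}

\noindent The second assertion follows from the first by $TT^*$ and Young's inequality. We prove the first in Section 3.3.

\begin{lemma}\label{lem:crude}
Let $\mathcal Y$ be a Banach function space. Suppose $\|e^{it\Delta}f\|_{L^2(I;\mathcal Y)}\le S_0^{1/2}\|f\|_2$ whenever $|I|\le|J|$ and $f$ has Fourier support in a set $\Sigma$. If $v$ has Fourier support in $\Sigma$, $\|v\|_{L^\infty L^2}\le E$, and $\|(i\partial_t+\Delta)v\|_{L^1L^2}\le\mu E$ with $\mu\ge1$, then $\|v\|_{L^2\mathcal Y}\lesssim(\mu S_0)^{1/2}E$.
\end{lemma}

\begin{proof}
Cut $J$ into $O(\mu)$ intervals on which the forcing term has $L^1L^2$ norm at most $E$. Apply Duhamel's formula on each interval and sum the squares.
\end{proof}

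\begin{lemma}\label{lem:Bern}
Let $W\ge0$ be a bounded function of $x_1$ with $W(a)\le(1+\ell|a-a'|)^4W(a')$. If $f\in L^2$ has Fourier support in $|\xi_1-\xi_1^0|\le2\ell$, then
$$\int W|(\partial_1-i\xi^0_1)f|^2\le C_*^2\ell^2\int W|f|^2,$$
where $C_*\ge1$ is an absolute constant.
\end{lemma}

\begin{proof}
We may take $\xi_1^0=0$. Then $\partial_1f$ is the convolution of $f$ in $x_1$ with $\ell^2h(\ell x_1)$ for a fixed Schwartz function $h$. Apply Cauchy--Schwarz and the hypothesis on $W$.
\end{proof}

Finally, for a bounded Lipschitz weight $\Psi(t,x_1)$, integration by parts and $\dv A=0$ give
\begin{multline}\label{eq:mass}
\frac{d}{dt}\int\Psi|f|^2=\int\partial_t\Psi|f|^2+2\int\partial_1\Psi\big(\im(\bar f\partial_1f)+A_1|f|^2\big)\\+2\int\Psi\im(\bar f\Lc f).
\end{multline}

\subsection{Proof of Proposition \ref{prop:slice}} Take $\delta_0=1/(2C_*)$. Choose $\varphi_0$ equal to $1$ on the ball of radius $\delta_0$ and supported in its double, so that $\Pi v=v$. Choose $\delta_1\le\min(\delta_0,\frac16)$ so small that the kernel of $\Pi$ has $L^1$ norm at most $\frac12$ on $\{|x_1|\ge1/(\delta_1L)\}$. By Lemma \ref{lem:Bern}, if $f$ lies in the range of $\Pi$ and $W$ is as in that lemma with $\ell=\delta_0L$, then
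\begin{equation}\label{eq:Garding}
2\int W\im(\bar f\partial_1f)\ge L\int W|f|^2.
\end{equation}
Write $H=\Lc v$ and $V=|v|+L^{-1}|\partial_1v|+N^{-1}|\nabla v|$. Then $\|V\|_2\lesssim E$. Lemma \ref{lem:Bern} and Plancherel's theorem in the variables other than $x_1$ give $\int mV^2\lesssim\int m|v|^2$.

\emph{Step 1: a weighted bound for $v$.} By (W1) and (W3), $m|A|\le\delta_1(Lm+r)$. Use \eqref{eq:mass} with $\Psi=\Phi$, together with (W2) and \eqref{eq:Garding}, to get
$$\frac{d}{dt}\int\Phi|v|^2\ge\frac L2\int m|v|^2-2rE^2-2\Gamma E\|H\|_2.$$
Integrating over $J$ and multiplying by $\Lambda$, we obtain
\begin{equation}\label{eq:Mor}
N\int_J\!\int mV^2\lesssim\Gamma\Lambda^2E^2.
\end{equation}

\emph{Step 2: slicing.} Cut $J$ into $O(\Gamma\Lambda^2)$ intervals $I$ such that
\begin{equation}\label{eq:I}
\int_I\big(\Lambda^2r+E^{-1}\|H\|_2\big)\,dt\le1.
\end{equation}
Let $f=\|v\|_q^{2-q}|v|^{q-2}v$, with $f=0$ at times when $v=0$. Then $\langle v,f\rangle=\|v\|_q^2$ and $\|f\|_{q'}=\|v\|_q$. For $j\in\Z$ let $f_j$ be the restriction of $f$ to the slice $\{j\le\Lambda\Phi<j+1\}$, and put $\beta_{I,j}=\|f_j\|_{L^2(I;L^{q'})}$. Since $q'\le2$,
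\begin{equation}\label{eq:beta}
\sum_{I,j}\beta_{I,j}^2\le\|v\|^2_{L^2L^q}.
\end{equation}

Let $\chi_j=\chi(\Lambda\Phi-j)$, where $0\le\chi\le1$ is smooth, equal to $1$ on $[-1,2]$ and supported in $[-2,3]$. Suppose that at some time $z$ lies in the $j$th slice and $\chi_j(z')\ne1$. Then $|x_1-x_1'|\ge1/(\delta_1L)$ by (W1). Our choice of $\delta_1$ and Young's inequality therefore give
$$\sum_j|\langle\Pi((1-\chi_j)v),f_j\rangle|\le\tfrac12\|v\|_q\|f\|_{q'}.$$
As $v=\Pi v$, it follows that
\begin{equation}\label{eq:dual}
\tfrac12\|v\|_{L^2L^q}^2\le\sum_{I,j}\Big|\int_I\langle\chi_jv,\Pi f_j\rangle\,dt\Big|.
\end{equation}

\emph{Step 3: the dual waves.} Fix $I=[t_-,t_+]$. Let $\zeta_j$ solve $(i\partial_t+\Delta)\zeta_j=\Pi f_j$ with $\zeta_j(t_+)=0$. Lemma \ref{lem:kernel} and Young's inequality in time give $\|\zeta_j\|_{L^2(I;L^q)}\lesssim S\beta_{I,j}$. Hence $\int_I\int|\zeta_j||\Pi f_j|\lesssim S\beta_{I,j}^2$, and \eqref{eq:mass} with $A=0$ and $\Psi=1$ yields
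\begin{equation}\label{eq:zeta1}
\|\zeta_j\|_{L^\infty(I;L^2)}^2\lesssim S\beta_{I,j}^2.
\end{equation}
Now use \eqref{eq:mass} with $A=0$ and $\Psi=\arctan(\Lambda\Phi-j)$. Here
$$\partial_1\Psi=\Lambda W_j,\qquad W_j=\langle\Lambda\Phi-j\rangle^{-2}m,\qquad|\partial_t\Psi|\le\delta_1\Lambda LW_j+\Lambda r.$$
By (W1), inequality \eqref{eq:Garding} applies with $W=W_j$. Since $\Lambda L=4N$ and $\int_I\Lambda r\le1$, we conclude from \eqref{eq:zeta1} that
\begin{equation}\label{eq:zeta2}
N\int_I\!\int W_j|\zeta_j|^2\lesssim S\beta_{I,j}^2.
\end{equation}
Note that \eqref{eq:zeta2} has no loss in $\Lambda$. This is the purpose of the slicing.

\emph{Step 4: summation.} Let $\mathbf 1_j$ be the indicator function of $\{-2\le\Lambda\Phi-j\le3\}$. These sets have bounded overlap, and $\mathbf 1_jm\lesssim W_j$. Condition (W1) implies $|\partial_1m|\lesssim Lm$, so
$$|\partial_t\chi_j|\lesssim\mathbf 1_j(Nm+\Lambda r),\qquad|\partial_1\chi_j|\lesssim\mathbf 1_j\Lambda m,\qquad|\partial_1^2\chi_j|\lesssim\mathbf 1_jNm.$$
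Combining these bounds with (W3), we get
$$|(i\partial_t+\Delta)(\chi_jv)|\lesssim\mathbf 1_j\big(NmV+\Lambda^2rV+|H|\big).$$
Integration by parts gives
$$\Big|\int_I\langle\chi_jv,\Pi f_j\rangle\,dt\Big|\le|\langle\chi_jv,\zeta_j\rangle(t_-)|+\int_I|\langle(i\partial_t+\Delta)(\chi_jv),\zeta_j\rangle|\,dt.$$
Sum in $j$ by Cauchy--Schwarz and bounded overlap. For the term $NmV$ use \eqref{eq:zeta2}, and for the other terms use \eqref{eq:zeta1} and \eqref{eq:I}. The result is
$$\sum_j\Big|\int_I\langle\chi_jv,\Pi f_j\rangle\,dt\Big|\lesssim\Big(E^2+N\int_I\!\int mV^2\Big)^{1/2}S^{1/2}\Big(\sum_j\beta_{I,j}^2\Big)^{1/2}.$$
Finally sum over the $O(\Gamma\Lambda^2)$ intervals. By \eqref{eq:Mor}, \eqref{eq:beta} and \eqref{eq:dual},
$$\|v\|^2_{L^2L^q}\lesssim\Gamma^{1/2}\Lambda ES^{1/2}\|v\|_{L^2L^q},$$
and the proposition follows. \qed

\subsection{Proof of Lemma \ref{lem:kernel}} The kernel of $e^{it\Delta}\Pi$ is the product of a Euclidean kernel, which is $O(\min(L^n,|t|^{-n/2}))$, and $d$ one-dimensional Weyl sums. Let $k_j(t)\lesssim N$ be the supremum over $y_j$ of the modulus of the $j$th sum. Weyl differencing and summation by parts give
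$$k_j(t)^2\lesssim\sum_{|h|\lesssim N}N\big(1+N\operatorname{dist}(\omega_jht,\Z)\big)^{-2},$$
where $\omega_j>0$ depends on the $j$th period. The integral of the $h$th term over $|t|\le\tau$ is $O(\tau N)$. For $h\neq0$ it is also $O(\tau+1/|h|)$. Therefore
$$\int_{|t|\le\tau}k_j^2\,dt\lesssim\tau N+\log(2+\tau N^2).$$
Take $\tau=2^iL^{-2}$ with $i\ge0$ an integer. Since $L^2\ge N$, the right side is $O(2^i\log(2\Lambda))$.

Interpolation with the $L^2$ bound gives
$$\|e^{it\Delta}\Pi\|_{L^{q'}\to L^q}\lesssim\Big(\min(L^n,|t|^{-n/2})\,N^{d-d'}\prod_{j\le d'}k_j(t)\Big)^\theta.$$
Integrate this over $\tau/2\le|t|\le\tau$, or over $|t|\le\tau$ when $i=0$. By H\"older's inequality the integral is at most a multiple of
$$N^{(d-d')\theta}\tau^{1-(n+d')\theta/2}(2^i\log(2\Lambda))^{d'\theta/2}\lesssim N^{(d-d')\theta}L^{(n+d')\theta-2}\,2^{i(1-n\theta/2)}\log(2\Lambda).$$
For $n\ge3$ the sum over $i$ converges, since $\theta>\frac45$. For $n=2$ only terms with $2^i\lesssim N^2$ occur, and $\sum2^{2i/q}\lesssim\lambda^4$. \qed

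\section{The Weight Construction}

We return to a smooth Schr\"odinger map on $J$ in the Coulomb gauge. Assume that we are in one of two cases:
\begin{itemize}
\item the \emph{subcritical case}: $\sigma>s_*-1$, and $q$ is large in terms of $\sigma$;
\item the \emph{critical case}: $\sigma=D/2-1$, $n\ge3$ and $D\ge5$.
\end{itemize}
Set $B=\|b\|_{L^2(J)}$, $K_0=\|\psi(0)\|_{B^\sigma_{2,1}}$, and
$$c_N=N^\sigma\big(\|P_N\psi(0)\|_2+\|G_N\|_{L^1L^2}\big),\qquad c=\sum_Nc_N.$$
By \eqref{eq:mass} with $\Psi=1$ and \eqref{eq:GN},
\begin{equation}\label{eq:c}
\|P_N\psi\|_{L^\infty L^2}\le N^{-\sigma}c_N,\qquad K\le c\le K_0+C(1+K^2)KB^2.
\end{equation}

\begin{prop}\label{prop:main}
There is $\gamma\ge0$, with $\gamma>0$ in the subcritical case, such that if $K,B\le R_1$ then
$$\|P_N\psi\|_{L^2Y}\le C(R_1)N^{-\gamma}c_N\quad\text{for all }N.$$
\end{prop}

\noindent In the rest of this section implicit constants may depend on $R_1$. In particular $c\lesssim1$.

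\subsection{Removing the High Frequencies} We first show that frequencies of $\psi$ above $M$ contribute only $O(1/M)$ to $A$ in $L^1L^\infty$. This uses the null structure of $F$.

\begin{lemma}\label{lem:null}
For dyadic $M\ge1$ we have $|A|\lesssim|\G|*|P_{\le M}\psi|^2+M^{-1}b^2$.
\end{lemma}

\begin{proof}
Let $\mathcal F(f,g)_{jk}=\frac12\im(f_j\bar g_k-f_k\bar g_j)$. This form is symmetric and real-bilinear, and $F=\mathcal F(\psi,\psi)$. With $\tilde\psi=\psi+P_{\le M}\psi$ we have
$$F=\mathcal F(P_{\le M}\psi,P_{\le M}\psi)+\mathcal F(P_{>M}\psi,\tilde\psi).$$
The first term gives the convolution in the statement. For the second, write $(df)_{jk}=\partial_jf_k-\partial_kf_j$ and
$$P_{>M}\psi=\nabla\phi+\omega,\qquad\phi=\Delta^{-1}\dv P_{>M}\psi,\qquad\omega_k=\Delta^{-1}\partial_jP_{>M}(d\psi)_{jk}.$$
The kernel of $\nabla\Delta^{-1}P_{>M}$ has $L^1$ norm $O(1/M)$, and $|d\psi|\lesssim|A||\psi|$ by \eqref{eq:structure}. So $\|\phi\|_Y\lesssim b/M$. By \eqref{eq:A1}, the norms of $M\omega$ and $d\tilde\psi$ in $L^3\cap L^{D,1}$ are $O(b)$. Now
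$$\mathcal F(P_{>M}\psi,\tilde\psi)=d\alpha+\mathcal R,\qquad\alpha=\tfrac12\im(\phi\bar{\tilde\psi}),\qquad\mathcal R=\mathcal F(\omega,\tilde\psi)-\tfrac12\im(\phi\,\overline{d\tilde\psi}).$$
The term $d\alpha$ contributes $\alpha-\nabla\Delta^{-1}\dv\alpha$ to $A$. Its supremum is at most a multiple of $\|\alpha\|_{B^{D/q}_{q,1}}\lesssim b^2/M$. For $\mathcal R$, define $\rho$ by $\frac1\rho=\frac13+\frac1p$, and note that $1<\rho<n$. By \eqref{eq:G} and H\"older's inequality,
$$\|\G*\mathcal R\|_\infty\lesssim\|\mathcal R\|_{L^{D,1}}+\|\mathcal R\|_\rho\lesssim b^2/M.\qedhere$$
\end{proof}

\subsection{The Weight}

\begin{lemma}\label{lem:weight}
There is $\delta_2=\delta_2(R_1)\in(0,\delta_1]$ with the following property. If $(4\lambda N/\delta_2)^{1/2}\le L\le4N$, then there are $\Phi$, $r$ and $\Gamma\lesssim\lambda$ satisfying the hypotheses of Proposition \ref{prop:slice}.
\end{lemma}

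\begin{proof}
Let $M$ be the largest dyadic number not exceeding $\delta_2L/(\lambda\Lambda)$. The hypothesis on $L$ says that $M\ge1$. Let $\kappa(a)=\langle a\rangle^{-1-1/q}$ and $\kappa_\nu(a)=\nu\kappa(\nu a)$. For dyadic $\nu\ge1$ put
$$m_\nu(t,x_1)=\int_X\kappa_\nu(x_1-x_1')|P_\nu\psi(t,z')|^2\,dz'.$$
Define
$$m=C_1\lambda\sum_{\nu\le M}\frac{c}{c_\nu}\nu^{D-2}m_\nu,\qquad\Phi(t,x_1)=\int_{-\infty}^{x_1}m(t,a)\,da,$$
$$r=C_2\lambda\Big(b^2+\sum_{\nu\le M}\frac{c}{c_\nu}\nu^{D-2}\|P_\nu\psi\|_2\|G_\nu\|_2\Big).$$
Terms with $c_\nu=0$ are omitted. The constants are chosen in the order $C_1$, $\delta_2$, $C_2$.

Since $D-2\le2\sigma$, \eqref{eq:c} gives
$$\Phi\lesssim\lambda c^2,\qquad\int_Jr\lesssim\lambda(B^2+c^2),\qquad m\lesssim\lambda Mc^2.$$
So we may take $\Gamma\lesssim\lambda$, and $\Lambda m\le\delta_1L$ if $\delta_2$ is small. Also $\kappa_\nu(a)\le(1+\nu|a-a'|)^2\kappa_\nu(a')$. Each $m_\nu$ inherits this inequality, and $M\le\delta_1L$. This proves (W1).

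For (W2), apply \eqref{eq:mass} to $P_\nu\psi$, with the weight $x_1'\mapsto\int_{-\infty}^{x_1-x_1'}\kappa_\nu$. By Cauchy--Schwarz and Lemma \ref{lem:Bern} with $\ell=\nu$,
$$\Big|\partial_t\int_{-\infty}^{x_1}m_\nu\Big|\lesssim(\nu+\|A\|_\infty)m_\nu+\|P_\nu\psi\|_2\|G_\nu\|_2.$$
Sum in $\nu$. We have $CMm\le\frac12\delta_1Lm$ if $\delta_2$ is small. Since $m\le\delta_1L$, we also have $C\|A\|_\infty m\le\frac12\delta_1Lm+C^2\|A\|_\infty^2$, and $\|A\|_\infty^2\lesssim b^2$ by \eqref{eq:A2}. Thus (W2) holds for large $C_2$.

For (W3), let $\G'=|z|^{1-D}\mathbf 1_{|z|\le1}+\kappa(x_1)$. By \eqref{eq:G}, $|\G|\lesssim\G'$ if $n\ge3$, and $|\G|\lesssim\lambda\G'+N^{-1}$ if $n=2$. In the latter case the constant $N^{-1}$ contributes $O(N^{-1}\|\psi\|_2^2)=O(b^2/M)$ to the convolution in Lemma \ref{lem:null}. We claim that
\begin{equation}\label{eq:claim}
\G'*|P_\nu\psi|^2\lesssim\nu^{D-2}m_\nu.
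\end{equation}
Indeed, $P_\nu\psi$ is reproduced by a kernel that has bounded $L^1$ norm and is $O(\nu^{D-1}\kappa_\nu(x_1))$ pointwise. So $|P_\nu\psi|^2\lesssim\nu^{D-1}m_\nu$. The function $m_\nu$ changes by a bounded factor over distances $1/\nu$, and the integral of $\G'$ over $|z|\le1/\nu$ is $O(1/\nu)$. This handles the part of $\G'$ where $|z|\le1/\nu$. On the remaining part $\G'(z)\lesssim\nu^{D-2}\kappa_\nu(x_1)$, because $D\ge3$. This proves \eqref{eq:claim}.

By Cauchy--Schwarz, $|P_{\le M}\psi|^2\le\sum_{\nu\le M}(c/c_\nu)|P_\nu\psi|^2$. Lemma \ref{lem:null} and \eqref{eq:claim} now give $|A|\le m+Cb^2/M$ if $C_1$ is large. As $1/M\lesssim\lambda\Lambda/L$, we obtain (W3).
\end{proof}

\subsection{Proof of Proposition \ref{prop:main}} Let $w=P_N\psi$ and $E=N^{-\sigma}c_N$. By \eqref{eq:A2} and \eqref{eq:c},
\begin{equation}\label{eq:crudeforce}
\|w\|_{L^\infty L^2}+\|\Lc w\|_{L^1L^2}\lesssim E,\qquad\|(i\partial_t+\Delta)w\|_{L^1L^2}\lesssim NE.
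\end{equation}

We first treat the $L^{p,2}$ norm. If $n=2$ then $\|w\|_{L^2L^2}\le E$. If $n\ge3$ we use the endpoint estimate $\|e^{it\Delta}f\|_{L^2(\R;L^{p,2}(\R^n))}\lesssim\|f\|_2$ of Keel and Tao \cite[Theorem 10.1]{KT}. Applied to each of the $O(N^d)$ Fourier modes in $y$, it gives the hypothesis of Lemma \ref{lem:crude} with $S_0\lesssim N^d$. Hence $\|w\|_{L^2L^{p,2}}\lesssim N^{(d+1)/2-\sigma}c_N$. This is acceptable, since $(d+1)/2\le D/2-1$.

For the $L^q$ norm let $L_0=\min((4\lambda N/\delta_2)^{1/2},4N)$ and $\Lambda_0=4N/L_0$, so that $N\lesssim\lambda\Lambda_0^2$. Take a smooth partition of unity in $\xi$ on $\{|\xi|\le2N\}$ consisting of:
\begin{itemize}
\item one cutoff $\Theta_0$, supported where $|\xi|\lesssim L_0$;
\item bump functions $\Theta$ adapted to balls $|\xi-\xi^0|\le\delta_0L$, where $L=\max_j|\xi^0_j|\in[L_0,4N]$, with $O(1)$ balls for each dyadic range of $L$.
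\end{itemize}
If $L_0=4N$ we use $\Theta_0$ alone. Lemma \ref{lem:kernel} (with $\xi^0=0$ and a wide bump $\varphi_0$), Lemma \ref{lem:crude} and \eqref{eq:crudeforce} give
$$\|\Theta_0w\|_{L^2L^q}\lesssim\lambda^{1/2}\Lambda_0S(N,L_0)^{1/2}E.$$

Now consider one of the other cutoffs $\Theta$. After permuting and reflecting the Euclidean coordinates we may assume $\xi_1^0=L$. The kernel of $\Theta$ lives at scale $1/L$ in $x$, so
$$\|[A\cdot\nabla,\Theta]w\|_2\lesssim L^{-1}\|\nabla A\|_\infty\|\nabla w\|_2\lesssim\Lambda b^2E.$$
Thus $\|\Lc\Theta w\|_{L^1L^2}\lesssim\Lambda E$. Lemma \ref{lem:weight} and Proposition \ref{prop:slice}, applied to each component, give
$$\|\Theta w\|_{L^2L^q}\lesssim\lambda^{1/2}\Lambda S(N,L)^{1/2}E.$$
Adding these bounds and inserting \eqref{eq:S}, we find
\begin{equation}\label{eq:final}
N^{D/q}\|w\|_{L^2L^q}\lesssim\lambda^{5/2}N^{D/2-1-\sigma}c_N\sum_{\substack{\Lambda\text{ dyadic}\\1\le\Lambda\lesssim N^{1/2}}}\Lambda^{2-(n+d')\theta/2}(\log(2\Lambda))^{1/2}.
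\end{equation}
In the critical case $\lambda=1$ and $(n+d')\theta\ge5\theta>4$, so the right side is $O(c_N)$. In general $n+d'\ge4$ if $D\ge4$, and $n+d'=3$ if $D=3$. The right side is then $O(N^{s_*-1-\sigma+5/q}c_N)$. In the subcritical case this exponent is negative for large $q$. \qed

\section{Well-Posedness and Scattering}

We prove the two theorems together. Write $Z=B^s_{2,\rho}$, where $\rho=2$ for $Z=H^s$, and $(s,\rho)=(D/2,1)$ for the critical space. In the first case choose $s_*-1<\sigma<s-1$. In the second take $\sigma=D/2-1$. In both cases $Z\subset B^{\sigma+1}_{2,1}$.

\subsection{Smooth Data} Let $u_0$ be smooth. On compact subintervals $J$ of the lifespan, $K$ and $B$ depend continuously on the endpoints of $J$. So we may argue by continuity.

\subsubsection{Large Data and Short Times} If $\|u_0-Q\|_{H^s}\le R$, then $K_0\le R_0$ for some $R_0=R_0(R)\ge1$, by Lemma \ref{lem:data}(i). Suppose that $J\subset[-T,T]$ with $T\le\frac12$, that $K\le2R_0$, and that $B\le1$. Then $c\le C(R_0)$ by \eqref{eq:c}. Use Bernstein's inequality for $N\le N_1$ and Proposition \ref{prop:main} for $N>N_1$. This gives
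$$B\le C(R_0)\big(T^{1/2}N_1^D+N_1^{-\gamma}\big).$$
Choose $N_1$ and then $T$, in terms of $R_0$, to make the right side small. Then $B\le\frac12$, and $K\le\frac32R_0$ by \eqref{eq:c}. The assumed bounds therefore persist, and by Lemma \ref{lem:smooth} the solution exists on $[-T,T]$.

\subsubsection{Small Data and All Times} Let $n\ge3$ and $\|u_0-Q\|_Z\le\varepsilon$. Then $K_0\lesssim\varepsilon$ by Lemma \ref{lem:data}(ii). Suppose that $K,B\le\varepsilon_1$ for a small constant $\varepsilon_1$. Then \eqref{eq:c} gives $K\le c\le2K_0$. Proposition \ref{prop:main} with $R_1=1$ gives $B\lesssim c\lesssim\varepsilon$. For $\varepsilon\ll\varepsilon_1$ the assumed bounds persist on every $J$, so the solution is global.

In both situations we have shown that
\begin{equation}\label{eq:apriori}
\|\nabla u\|_{L^2L^\infty}+\|\nabla u\|_{L^\infty L^D}\le C,
\end{equation}
on $[-T,T]$ or on $\R$, where $C$ depends only on the bound for the data.

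\subsection{Rough Data} We use the method of Bona and Smith \cite{BS} with frequency envelopes, as presented in \cite{IT}. Time norms are now taken over $[-T,T]$ or $\R$, and constants may depend on $R$. Let
$$u_0^j=\frac{P_{\le2^j}u_0}{|P_{\le2^j}u_0|},\qquad a_j=\sum_{l\ge0}2^{-|j-l|/2}2^{sl}\|P_{2^l}(u_0-Q)\|_2.$$
The denominator is at least $\frac12$ for $j\ge j_0$, where $j_0$ depends only on $R$ in Theorem \ref{thm:local} and $j_0=0$ in Theorem \ref{thm:global}. The maps $u_0^j$ are smooth and converge to $u_0$ in $L^2$. Both $\|u_0^j-Q\|_Z$ and $\|a\|_{\ell^\rho}$ are $O(\|u_0-Q\|_Z)$. After decreasing $T$ or $\varepsilon$, the corresponding solutions $u^j$ therefore satisfy \eqref{eq:apriori} uniformly in $j$.

Fix an integer $k\ge s+1$. At time $0$ we have
\begin{equation}\label{eq:BS}
\|u^{j+1}-u^j\|_2\lesssim2^{-sj}a_j,\qquad\|u^j-Q\|_{H^k}\lesssim2^{(k-s)j}a_j.
\end{equation}
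By Lemma \ref{lem:diff}, \eqref{eq:tame} and \eqref{eq:apriori}, these bounds hold at all times. They imply
$$2^{sl}\|P_{2^l}(u^{j+1}-u^j)\|_{L^\infty L^2}\lesssim2^{-|j-l|}a_j.$$
So $u^j$ converges in $Z_Q$, uniformly in time, to a solution $u$ with data $u_0$, and
\begin{equation}\label{eq:tail}
\|u-u^j\|_{L^\infty Z}\lesssim\|(a_i)_{i\ge j}\|_{\ell^\rho}.
\end{equation}
Taking $j=j_0$ gives $\|u-Q\|_{L^\infty Z}\lesssim\|u_0-Q\|_Z$. The bound \eqref{eq:apriori} passes to the limit, and uniqueness follows from Lemma \ref{lem:diff}.

To prove continuity, consider a sequence of data converging in $Z_Q$. The envelopes converge in $\ell^\rho$, so the right side of \eqref{eq:tail} tends to $0$ uniformly along the sequence. For fixed $j$, the regularized solutions converge in $L^\infty L^2$ by Lemma \ref{lem:diff} and are bounded in $L^\infty H^k$ by \eqref{eq:BS}. They therefore converge in $L^\infty Z$. This proves continuous dependence and completes the proof of Theorem \ref{thm:local}.

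\subsection{Scattering} In the setting of Theorem \ref{thm:global} the maps $u^j$ stay close to $Q$. Their stereographic coordinates satisfy (see \cite{IK1})
$$(i\partial_t+\Delta)\mathfrak z^j=\frac{2\bar{\mathfrak z}^j}{1+|\mathfrak z^j|^2}\,\nabla\mathfrak z^j\cdot\nabla\mathfrak z^j.$$
The right side has $L^1(\R;L^2)$ norm at most $2\|\mathfrak z^j\|_{L^\infty L^2}\|\nabla\mathfrak z^j\|_{L^2L^\infty}^2$, which is finite. Hence $e^{-it\Delta}\mathfrak z^j(t)$ converges in $L^2$ as $t\to\pm\infty$. It is bounded in $H^k$, so it also converges in $Z$. By \eqref{eq:tail}, $\mathfrak z^j\to\mathfrak z$ in $L^\infty(\R;Z)$. It follows that $e^{-it\Delta}\mathfrak z(t)$ is Cauchy in $Z$ as $t\to\pm\infty$, which completes the proof of Theorem \ref{thm:global}.

\section{Concluding Remarks}

\begin{remark}
The restrictions on $D$ come from the exponent of $\Lambda$ in \eqref{eq:final}. As $q\to\infty$ it tends to $2-\frac12(n+\min(d,2))$. This is negative when $n\ge3$ and $D\ge5$, where we reach the critical regularity. It vanishes on $\R^3\times\T$ and on $\R^2\times\T^d$ with $d\ge2$, where we lose an arbitrarily small amount. It is positive on $\R^2\times\T$, and we do not know whether the exponent $7/4$ can be lowered to $3/2$ there.
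\end{remark}

\begin{remark}
We have not treated the critical Sobolev space $H^{D/2}$. Summability of the sequence $c_N$ is used both to bound $\nabla u$ in $L^2L^\infty$ and to normalize the weight.
\end{remark}

\begin{remark}
The cases $n=1$ and $n=0$ remain open. For $n=1$ the kernel in \eqref{eq:G} does not decay, and the free gain in $\Lambda$ is too small to absorb the loss in Proposition \ref{prop:slice}. On a torus there is no direction of escape, so the weight $\Phi$ has no analogue.
\end{remark}

\end{document}
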